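\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Rot}{Rot}

\title[Diffusion thresholds and bounded deviations]{Optimal diffusion thresholds, bounded deviations and the Franks--Misiurewicz conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Capi\'nski, Gr\"oger, Passeggi and Tal gave thresholds for the vertical displacement of an orbit beyond which a non-wandering torus homeomorphism with some twisting must diffuse. We find the optimal thresholds. We then drop the non-wandering hypothesis and bound the deviations explicitly for all homeomorphisms homotopic to a Dehn twist, and for all those whose rotation set contains a horizontal segment. We also prove that if the rotation set is a non-degenerate segment, of any slope, then the perpendicular deviations are bounded. Together with a theorem of Passeggi and Sambarino, this proves the remaining case of the Franks--Misiurewicz conjecture.
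\end{abstract}

\maketitle

\section{Introduction}

Diffusion and rotation are asymptotic notions, but only finite pieces of orbits can be observed. The two are linked by bounds on the \emph{deviations}, that is, on the amount by which an orbit can run ahead of what the rotation set allows.

For torus homeomorphisms homotopic to the identity, such bounds exist when the rotation set has interior \cite{AZ,LT}, and may fail when it is a point \cite{KT}. When it is a segment, the perpendicular deviations are known to be bounded if the segment has rational slope and contains rational points \cite{D,GKT}, if the map has a periodic point \cite{ST}, or if the map is minimal \cite{Koc}. In the Dehn twist classes, Addas-Zanata, Tal and Garcia \cite{ATG} treated rational endpoints of the vertical rotation interval and gave an explicit criterion for diffusion. Corr\^ea and Kocsard \cite{CoK} have announced a proof for the case in which this interval is a single irrational number. For non-wandering maps, Capi\'nski, Gr\"oger, Passeggi and Tal \cite{CGPT}, building on \cite{PT}, found thresholds that involve only the vertical displacement in one step, and used them in computer-assisted proofs.

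\smallskip

Segments without rational points are tied to a conjecture of Franks and Misiurewicz \cite{FM}. It predicts that a non-degenerate segment which is a rotation set has a rational endpoint if its slope is irrational, and contains a rational point if its slope is rational. For irrational slopes, Le Calvez and Tal \cite{LT} excluded a rational interior point, while Avila announced a counterexample with no rational point. The case of rational slope has remained open. Koropecki, Passeggi and Sambarino \cite{KPS} settled it for extensions of irrational rotations, and Passeggi and Sambarino \cite{PS} reduced it to the boundedness of the deviations.

\smallskip

This article first makes the thresholds of \cite{CGPT} optimal. It then bounds the deviations by a different method, which needs no recurrence, periodic points or rationality assumptions, and which supplies the missing step in the conjecture.

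\subsection{Theoretical results}

Let $x,y$ be the coordinates of $\R^2$, let $S$ and $T$ be the translations by $(1,0)$ and $(0,1)$, and put $\A=\R^2/S$. For $k\in\Z$, let $\cH_k$ be the set of homeomorphisms $F$ of $\R^2$ with
$$FS=SF,\qquad FT=S^kTF.$$
These are the lifts of the homeomorphisms of $\T^2$ homotopic to the identity ($k=0$) or to the Dehn twist $(x+ky,y)$. We write $f$ for the map induced on $\A$, and set
$$X_n=x\circ F^n-x,\qquad Y_n=y\circ F^n-y,\qquad N(F)=\max|Y_1|.$$
The map has \emph{bounded diffusion} if $\sup_n\max|Y_n|<\infty$, and \emph{unbounded diffusion} otherwise. The \emph{rotational difference} of two fixed points $z_0,z_1$ of $f$ is the integer $|X_1(z_0)-X_1(z_1)|$.

\begin{mainthm}\label{t.sharp}
Let $F\in\cH_k$ lift a non-wandering homeomorphism of $\T^2$. If $k=0$, assume that $f$ has two fixed points with rotational difference $\rho\geq1$. Put
$$M(N)=\begin{cases}
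N+2&\text{if }|k|\geq2,\text{ or if }k=0\text{ and }\rho\geq2,\\
\min\{2N+2,\,N+3\}&\text{if }|k|=1,\\
2N+2&\text{if }k=0\text{ and }\rho=1.
\end{cases}$$
If $|Y_n(z)|\geq M(N(F))$ for some $z$ and $n$, then $F$ has unbounded diffusion.

All these thresholds are optimal: for each $k$ and $\rho$, and all $N,\eps>0$, there is such a map with bounded diffusion, $N(F)\leq N$ and $\sup_n\max|Y_n|>M(N)-\eps$.
\end{mainthm}

The thresholds in \cite[Theorems 1 and 2]{CGPT} are $\min\{3N+2,N+4\}$ for Dehn twists, and $6N+2$, $4N+2$, $2N+2$ for $\rho=1$, $\rho=2$, $\rho\geq3$.\footnote{The displayed definition of $N$ in \cite{CGPT} has no absolute value. We use the two-sided quantity, as do the proof of their Theorem 2 and their applications.} For the non-twist examples studied there, the displacement to be validated drops from $10$ to $4$.

\smallskip

The remaining results hold for arbitrary homeomorphisms. Write $\osc=\sup-\inf$, and let $\rho^+=\lim\frac1n\max Y_n$ and $\rho^-=\lim\frac1n\min Y_n$. For $k=0$, the \emph{rotation set} $\Rot(F)$ consists of the limits of sequences $(F^{n_i}(z_i)-z_i)/n_i$ with $n_i\to\infty$. It is compact and convex \cite{MZ}, and its projection to the $y$-axis is $[\rho^-,\rho^+]$.

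\begin{mainthm}\label{t.explicit}
Let $F\in\cH_k$. The inequalities
$$n\rho^--K\leq Y_n(z)\leq n\rho^++K\qquad(z\in\R^2,\ n\geq0)$$
hold in each of the following cases.
\begin{enumerate}
\item $k\neq0$, with
$$K=2+\max\Big\{\osc Y_1,\ \frac{\osc(X_1-ky)+4}{|k|}\Big\}.$$
\item $k=0$ and $\Rot(F)$ contains a horizontal segment of length $\ell>0$, with
$$K=\frac{6\osc X_1}{\ell}\,\big(\lceil14/\ell\rceil\osc Y_1+3\big).$$
\end{enumerate}
\end{mainthm}

In particular, a single orbit climbing more than $K$ forces $\rho^+>0$. If $k=0$ and $f$ has fixed points with rotational difference $\ell\geq1$, such an orbit forces $\Rot(F)$ to have non-empty interior. Unlike $M$, the constant $K$ involves the horizontal displacement, and we do not claim that it is optimal.

\begin{mainthm}\label{t.segment}
Let $F\in\cH_0$, and suppose that $\Rot(F)$ is a segment of length $\ell>0$ in the line $\{w:\langle w,v\rangle=\alpha\}$, where $\|v\|=1$. Then
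$$|\langle F^n(z)-z,v\rangle-n\alpha|\leq C\qquad(z\in\R^2,\ n\in\Z),$$
where $C$ depends only on $\ell$ and on $\max\|F(z)-z\|$.
\end{mainthm}

\begin{maincor}\label{c.FM}
Suppose that $\Rot(F)$ is a non-degenerate segment. If its slope is rational, then it contains a rational point. The same conclusion holds if its supporting line contains a rational point.
\end{maincor}

\section{Previous results}\label{s.prev}

We collect the results that are used without proof. The first is due to Ker\'ekj\'art\'o; see \cite{CK}.

\begin{lemma}\label{l.ker}
Each component of a finite intersection of bounded Jordan domains of the plane is a Jordan domain.
\end{lemma}

An \emph{annular continuum} is a continuum $\cC\subset\A$ whose complement has exactly two components, a neighborhood $\cU^+$ of the upper end and a neighborhood $\cU^-$ of the lower end. A \emph{circloid} is an annular continuum that is minimal for inclusion.

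\begin{lemma}\label{l.circ}
Let $\cC$ be an invariant circloid of a non-wandering homeomorphism of $\A$ isotopic to the identity, and fix a lift. Then all points of $\cC$ have the same rotation number, which is also the prime end rotation number of both $\cU^+$ and $\cU^-$.
\end{lemma}

Indeed, a non-degenerate rotation interval would give periodic points in $\partial\cC=\partial\cU^+$ with different rotation numbers \cite[Theorem G]{KP}. This is excluded by \cite[Corollary 2.7]{GKT}, which rests on \cite{KLN}. The prime end rotation numbers lie in the rotation interval by \cite{Mat}.

The examples use a standard consequence of Poincar\'e recurrence, which goes back to \cite{OU}.

\begin{lemma}\label{l.pert}
Let $O$ be a connected open set invariant under an area-preserving homeomorphism $f_0$ of $\T^2$. Given two non-empty open subsets of $O$, there is an area-preserving homeomorphism $\varphi$, supported in $O$ and arbitrarily close to the identity, such that some orbit of $\varphi f_0$ visits both.
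\end{lemma}

The last two results are needed only for Corollary \ref{c.FM}.

\begin{thm}[\cite{PS}]\label{t.PS}
If $\Rot(F)$ is a non-degenerate segment of rational slope without rational points, then the deviations of $F$ in the perpendicular direction are unbounded.
\end{thm}

\begin{thm}[\cite{Kw,BCL}]\label{t.proj}
If a projective transformation in $\mathrm{SL}(3,\Z)$ maps a rotation set to a bounded subset of the plane, then the image is also a rotation set.
\end{thm}

\section{Proof of the theoretical results}

A \emph{cut} is a properly embedded line in $\A$ joining the two ends. Its lifts to $\R^2$ are pairwise disjoint and are ordered from left to right. Label them by real numbers in such a way that $S$ raises the label by $1$. The \emph{counting function} $j$ of the cut assigns to $z\in\R^2$ the largest label of a lift that contains $z$ or has $z$ on its right. It satisfies $j\circ S=j+1$ and is constant along paths that avoid the lifts.

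If a lift of one cut lies in the closed strip between two consecutive lifts of another, the difference of their counting functions has oscillation at most $1$. All this applies equally to arcs joining the two boundary circles of a closed annulus.

\subsection{Diffusion for non-wandering maps}

As in \cite{CGPT}, we bound the height of an invariant circloid by means of horizontal arcs and prime ends. The gain comes from using two arcs, placed as far apart as possible. Optimality is proved in Section \ref{s.ex}.

\begin{proof}[Proof of the thresholds in Theorem \ref{t.sharp}]
Assume that $F$ has bounded diffusion, and write $N=N(F)$. Every open set $B\subset\A$ contains a point that projects to a recurrent point of $\T^2$. Its orbit is bounded, so it visits some $T^iB$ twice. Hence $f$ is non-wandering.

The set $L=\bigcup_{n\in\Z}f^n\{y<0\}$ is open, connected, invariant and bounded above, and $L\subset TL$. Let $\cU^+$ be the upper component of $\A\setminus\overline L$, and $\cU^-$ the lower component of $\A\setminus\overline{\cU^+}$. Then $\cC=\A\setminus(\cU^+\cup\cU^-)$ is an invariant circloid \cite{J}. Let $\omega$ be its rotation number, and write $y(\cC)=[a,b]$.

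Suppose that $p\geq1$ and $\cC\cap T^p\cC=\emptyset$. Then $A_p=\cU^+\cap T^p\cU^-$ is an invariant open annulus. We denote by $\widehat A_p$ its prime end compactification. By Lemma \ref{l.circ}, the boundary circles of $\widehat A_p$ have rotation numbers $\omega$ and $\omega+pk$.

If $k\neq0$, then $\cC$ and $T^p\cC$ have different rotation numbers, so they are disjoint for all $p\geq1$. In this case put $d=p|k|$.

If $k=0$, put $p=1$ and $d=\rho$. Let $z$ be a fixed point with rotation number $r\neq\omega$; at least one of the two given points is of this kind. It lies in no translate of $\cC$, so after a vertical translation it lies in a component $A$ of $\cU^+\cap T\cU^-$. We claim that $A$ contains an essential loop. If not, a lift $\widetilde A$ is disjoint from $S\widetilde A$ and is invariant under $S^{-r}F$. Some arc in $\widetilde A$ lands at a lifted prime end $e$ of $\cU^+$ or of $T\cU^-$. All the points $S^{-rn}F^ne$ are then accessible from $\widetilde A$. They lie within distance $1$ of $e$, since otherwise a crosscut in $\widetilde A$ would meet its translate. This gives $r=\omega$, a contradiction. The essential loop separates $\cC$ from $T\cC$, so $A_1$ is defined and contains $z$.

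In every case, then, $\widehat A_p$ contains two orbits whose rotation numbers differ by $d$. Let $m$ be an integer with $md\geq2$. We claim that
\begin{equation}\label{e.height}
b-a\leq mN+p.
\end{equation}
Otherwise choose $a+p<y_0<y_1<b$ with $y_1-y_0>mN$. The circle $\{y=y_i\}$ meets both $\cC$ and $T^p\cC$, so it contains an arc $\sigma_i$ that joins them through $A_p$. By the choice of heights,
$$\sigma_0\cap f^{-m}\sigma_1=\emptyset=\sigma_1\cap f^{-m}\sigma_0,$$
endpoints included, and so the same holds in $\widehat A_p$. Let $j_i$ be a counting function of $\sigma_i$ in $\widehat A_p$. Both $j_1\circ F^m-j_0$ and $j_0\circ F^m-j_1$ have oscillation at most $1$. Hence $\osc(j_0\circ F^{2m}-j_0)\leq2$. Summing along the two orbits gives $2md\leq2$, a contradiction.

Every orbit lies in a translate of $\cC$ or of $A_1\subset\{a<y<b+1\}$. So \eqref{e.height} gives $|Y_n|<mN+p+1$. Take $(m,p)=(1,1)$ in the first case of the theorem, both $(2,1)$ and $(1,2)$ in the second, and $(2,1)$ in the third.
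\end{proof}

\subsection{A moving window}\label{ss.window}

We now drop all recurrence assumptions. The plan is to follow a horizontal band that rises slightly faster than every orbit. If the deviations are large, the band is tall, and it is crossed both by points coming from below it and by points bound for the region above it. These two kinds of crossings are disjoint, which leaves no room for shear. Sets built from iterates of half-cylinders, and vertical rays landing on them, also appear in \cite{ATG}. Here the band is chosen so that both crossings touch its boundary exactly.

Let $F\in\cH_k$. For later use, when $k=0$ we allow $T$ to be the translation by $(\xi,1)$, for any $\xi\in\R$. Fix a rational $\beta>\rho^+$ and an integer $m\geq1$. Define $V$, and choose a number $N$ and an integer $\nu\geq1$, so that
\begin{equation}\label{e.data}
\begin{gathered}
V=\max_{n\geq0}\,(\max Y_n-n\beta),\qquad |Y_n-n\beta|\leq N\ \text{ for }0\leq n\leq m,\\
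Y_n\leq n\beta-1\ \text{ for }n\geq\nu.
\end{gathered}
\end{equation}
In this subsection we assume $V>N+2$. Choose an integer $q\geq1$ with $q\beta\in\Z$. The parameter $s$ always ranges over $q^{-1}\Z$, and we write
$$s'=s+m\beta,\qquad G=F^m,\qquad g=f^m.$$
The band is $\{a_s\leq y\leq b_s\}$, where
\begin{align*}
b_s&=\max\{y(f^nz):\ n\geq0,\ y(z)\leq s-n\beta\},\\
a_s&=\min\{y(z):\ n\geq0,\ y(f^nz)\geq b_{s+n\beta}\}.
\end{align*}

\begin{lemma}\label{l.window}
Both extrema are attained with $n<\nu$. We have
$$s\leq a_s<s+1,\qquad s+V-1<b_s\leq s+V,$$
and
\begin{equation}\label{e.P}
y(z)<a_s\quad\Longrightarrow\quad y(f^nz)<b_{s+n\beta}\ \text{ for all }n\geq-m.
\end{equation}
\end{lemma}

\begin{proof}
Clearly $s\leq b_s\leq s+V$, and the times $n\geq\nu$ contribute at most $s-1$. Take $z_0,n_0$ with $Y_{n_0}(z_0)=n_0\beta+V$. Translating $z_0$ so that $y(z_0)+n_0\beta\in(s-1,s]$ gives $b_s>s+V-1$. Translating it so that $y(f^{n_0}z_0)-b_{s+n_0\beta}\in[0,1)$ gives $a_s<s+1$. In the definition of $a_s$, the times $n\geq\nu$ contribute more than $s+V$. So both extrema are attained, by compactness.

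Suppose that $y(z)<s$ and $y(f^nz)\geq b_{s+n\beta}$ with $n\geq0$. Since $f^n$ is open, a nearby point satisfies both inequalities strictly, against the definition of $b_{s+n\beta}$. Thus $a_s\geq s$.

For $n\geq0$, \eqref{e.P} follows from the definition of $a_s$. For $-m\leq n<0$ we have $y(f^nz)<s+1+n\beta+N<b_{s+n\beta}$, because $V>N+2$.
\end{proof}

We construct two cuts $\Gamma_s^\pm$, each with a marked point. Let $(z,n)$ realize $b_s$, with $n<\nu$. The open vertical ray below $z$ lies in $\{y<a_{s-n\beta}\}$, so its image under $f^n$ lies in $\{y<b_s\}$. Follow this image from the marked point $f^nz$ until it first reaches height $a_s$. Extend the resulting arc by a vertical ray at each end. This is $\Gamma^+_s$.

Next let $(z,n)$ realize $a_s$, with $n<\nu$. The open vertical ray above $f^nz$ lies in $\{y>b_{s+n\beta}\}$, so its image under $f^{-n}$ lies in $\{y>a_s\}$. Follow it from the marked point $z$ until it first reaches height $b_s$, and extend vertically. This is $\Gamma_s^-$. We make these choices so that $\Gamma^\pm_{s+1}=T\Gamma^\pm_s$.

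\begin{lemma}\label{l.curve}
There is an essential simple closed curve $c_s$ that meets each of the four cuts $\Gamma_s^\pm$ and $g^{-1}\Gamma^\pm_{s'}$ only at its marked point. The part of each cut before that point is below $c_s$, and the part after it is above $c_s$. Moreover, $c_{s+1}=Tc_s$.
\end{lemma}

\begin{proof}
Cuts are oriented upwards. Consider the open connected sets
$$L=\bigcup_{-\nu\leq i\leq m}f^{-i}\{y<a_{s+i\beta}\},\qquad U=\bigcup_{0\leq i\leq m+\nu}f^{-i}\{y>b_{s+i\beta}\}.$$
They are disjoint by \eqref{e.P}. By construction, each of the four cuts lies in $L$ before its marked point and in $U$ after it. Apply Lemma \ref{l.ker} in the plane $\A\cup\{+\infty\}$. It shows that the upper component of $\A\setminus\overline L$ is bounded by a simple closed curve $c_s$. This curve has $U$ above it and $L$ below it.
\end{proof}

Label each lift of $\Gamma_s^\pm$ by the abscissa of its lower vertical ray, and let $j_s^\pm$ be the counting functions. Let $t_s$ be the abscissa of the upper ray of a lift of $\Gamma_s^+$ minus that of its lower ray, so that $t_{s+1}=t_s$. The functions
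$$\phi_s^\pm=j^\pm_{s'}\circ G-j_s^\pm$$
are defined on $\A$. They measure horizontal displacement relative to the cuts.

\begin{lemma}\label{l.phi}
The following hold.
\begin{enumerate}
\item[(a)] $|\phi_s^+-\phi_s^-|\leq2$ and $\osc(\phi_s^+-\phi_s^-)\leq2$.
\item[(b)] The oscillation of $\phi_s^+$ on $c_s$ is at most $1$.
\item[(c)] On and above $c_s$,
$$\inf_{y\geq b_s}X_m-1\leq\phi_s^++t_{s'}-t_s\leq\sup_{y\geq b_s}X_m+1.$$
\item[(d)] On and below $c_s$,
$$\inf_{y\leq a_s}X_m-1\leq\phi_s^-\leq\sup_{y\leq a_s}X_m+1.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) In $\{a_s<y<b_s\}$ the cuts $\Gamma_s^+$ and $\Gamma_s^-$ lie on opposite sides of $c_s$, and elsewhere they are vertical. So a lift of one lies in the closed strip between consecutive lifts of the other. Hence $j_s^+-j_s^-$ has absolute value and oscillation at most $1$. The same holds for $s'$.

(b) Parametrize the lift $\widetilde c_s$ by $u\in\R$, with $S$ acting as $u\mapsto u+1$. By Lemma \ref{l.curve}, the restrictions to $\widetilde c_s$ of $j_s^+$ and of $j_{s'}^+\circ G$ both have the form $\lfloor u-u_0\rfloor+\text{const}$.

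(c) Let $\Pi$ be the closed topological half-plane above $\widetilde c_s$, and let $z\in\Pi$. The functions $J=j_s^++t_s$ and $J'=j^+_{s'}+t_{s'}$ label lifts by their upper abscissas. Let $\Gamma$ be the lift of $\Gamma_s^+$ with upper abscissa $J(z)+1$, and $\Gamma'$ the lift of $\Gamma^+_{s'}$ with upper abscissa $J'(Gz)$. Then $z$ is strictly to the left of $\Gamma$, and is on or to the right of $G^{-1}\Gamma'$.

By Lemma \ref{l.curve}, $R=\Gamma\cap\Pi$ is the upper vertical ray of $\Gamma$, and $R'=G^{-1}\Gamma'\cap\Pi$ is the preimage of the upper vertical ray of $\Gamma'$. Suppose that
$$J'(Gz)>J(z)+1+\sup_{y\geq b_s}X_m.$$
Then all points of $G(R)$ have abscissa less than $J'(Gz)$. So $R$ is disjoint from $R'$, and its high points show that it lies to the left of $R'$. The part of $\Pi$ to the left of $R$ is therefore to the left of $R'$. This contradicts the position of $z$. The lower bound follows in the same way, using the lifts with upper abscissas $J(z)$ and $J'(Gz)+1$.

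(d) Repeat the proof of (c) below $\widetilde c_s$, with the lower vertical rays of $\Gamma_s^-$ and $\Gamma_{s'}^-$.
\end{proof}

\subsection{Deviations for maps homotopic to Dehn twists}

\begin{proof}[Proof of Theorem \ref{t.explicit}(1)]
After reflecting the coordinates, it suffices to prove the upper bound for $k>0$. Take $m=1$ and $N=\osc Y_1+\beta-\rho^+$, and suppose that $V>N+2$. Apply (a), (c) and (d) of Lemma \ref{l.phi} at a point of $c_s$. This gives
$$t_{s+\beta}-t_s\geq\inf_{y\geq b_s}X_1-\sup_{y\leq a_s}X_1-4\geq k(V-2)-\osc(X_1-ky)-4.$$
The left side sums to zero over $0\leq s<1$. Hence in any case $V\leq K+\beta-\rho^+$. Since $Y_n\leq n\beta+V$, the result follows on letting $\beta\downarrow\rho^+$.
\end{proof}

\subsection{Rotation sets containing a horizontal segment}

The next inequality is the main step. It says that large vertical deviations force the horizontal displacement to be nearly an affine function of the vertical one.

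\begin{prop}\label{p.main}
Let $k=0$, let $\beta,m,V,N,\nu$ be as in \eqref{e.data}, and put
$$H=\osc X_m,\qquad r=\frac{3N+9}{V+2N+5}.$$
There is $\tau\in\R$ with $|\tau|\,m(\beta-\rho^+)\leq2H+4$ such that, for all $n\geq1$,
$$\osc(X_{mn}-\tau Y_{mn})\leq n(rH+7)+5\nu\osc X_1+4.$$
\end{prop}

If $V\leq N+4$, then $r\geq1$ and $\tau=0$ works. So assume $V>N+4$. Put
$$I=[\min X_m-3,\ \max X_m+3].$$
Let $\kappa_s$ be a value taken by $\phi_s^+$ on $c_s$, chosen so that $\kappa_{s+1}=\kappa_s$. By Lemma \ref{l.phi}, we have $\phi_s^+\in I$ on and below $c_s$. Comparing with (c) on $c_s$ gives
\begin{equation}\label{e.dt}
|t_{s'}-t_s|\leq H+4.
\end{equation}

\begin{lemma}\label{l.zones}
For each $z\in\A$ there is $\zeta\in[y(z)-N,\,y(z)]$ with these properties:
\begin{enumerate}
\item if $s<\zeta-1$, then $\phi_s^+(z)+t_{s'}-t_s\in I$;
\item if $s>\zeta+N+1-V$, then $\phi_s^+(z)\in I$;
\item if both inequalities hold, then $|\phi_s^+(z)-\kappa_s|\leq3$.
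\end{enumerate}
\end{lemma}

\begin{proof}
Let $u$ and $v$ be the minimum and the maximum of the functions $y$ and $y\circ g-m\beta$, so that $v-u\leq N$. Let $O_h$ be the component of $\{u>h\}$ that is a neighborhood of the upper end, and put $\zeta=\sup\{h:z\in O_h\}$. Clearly $\zeta\leq y(z)$, and the vertical ray above $z$ shows that $\zeta\geq y(z)-N$.

Suppose that $s<\zeta-1$. If $z$ is on or above $c_s$, then (1) follows from Lemma \ref{l.phi}(c). If $z$ is below $c_s$, follow a path in $O_{s+1}$ from $z$ towards the upper end until it first meets $c_s$, at $z^*$. The parts of $\Gamma_s^-$ and $g^{-1}\Gamma_{s'}^-$ on or below $c_s$ lie in
$$\{y\leq a_s\}\cup g^{-1}\{y\leq a_{s'}\}\subset\{u<s+1\}.$$
So the path avoids both cuts, and $\phi_s^-(z)=\phi_s^-(z^*)$. By Lemma \ref{l.phi}(a),
\begin{equation}\label{e.below}
|\phi_s^+(z)-\phi_s^+(z^*)|\leq2,
\end{equation}
and (1) follows from (c) at $z^*$.

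Now suppose that $h=s+V-1-N>\zeta$, so that $z\notin O_h$. The set $\{v>h+N\}$ is a union of two connected neighborhoods of the upper end, and it lies in $\{u>h\}$. Hence it lies in $O_h$. Go vertically down from $z$ to the first point where $u\leq h$. Continue to the lower end inside $\{y\leq h\}$ or inside $g^{-1}\{y\leq h+m\beta\}$. This path avoids $O_h$, so it avoids
$$\{y\geq b_s\}\cup g^{-1}\{y\geq b_{s'}\}\subset\{v>h+N\}.$$
It therefore avoids the parts of $\Gamma_s^+$ and $g^{-1}\Gamma^+_{s'}$ on or above $c_s$. If $z$ is above $c_s$ and $z^*$ is the first point of the path on $c_s$, we obtain
\begin{equation}\label{e.above}
\phi_s^+(z)=\phi_s^+(z^*).
\end{equation}
This proves (2), since $\phi_s^+\in I$ on and below $c_s$. Finally, (3) follows from \eqref{e.below}, \eqref{e.above} and Lemma \ref{l.phi}(b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.main}]
We average over the position of the window. Write $\int_{s_1}^{s_2}ds$ for $q^{-1}\sum_{s_1\leq s<s_2}$, with the usual sign convention when $s_2<s_1$. Put
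$$w_1=\lceil V+N+1\rceil,\quad w_2=\lceil N+2\rceil,\quad W=w_1+w_2,\quad W_0=\lfloor V-N-3\rfloor.$$
Then $W\geq3N+7$ and $1-W_0/W\leq r$. Let $\mathcal J(z)=\lfloor y(z)\rfloor+[-w_1,w_2)$. We estimate in two ways the average
$$\Theta(z)=\frac1W\int_{\mathcal J(z)}\phi_s^+(z)\,ds.$$

\emph{First estimate.} Take $\zeta$ from Lemma \ref{l.zones} and put $e=\lfloor\zeta+N+1-V\rfloor+1$. The integers $e$ and $e+W_0\leq\zeta-1$ divide $\mathcal J(z)$ into three intervals. Part (1) of the lemma applies on the first, part (2) on the third, and all three parts on the middle one. The integral of $t_{s'}-t_s$ over an interval of integer length vanishes. The integral of $\kappa_s$ over the middle interval does not depend on $z$. Therefore
\begin{equation}\label{e.first}
\Theta(z)\in I\ \text{ for all }z,\qquad\osc\Theta\leq(1-W_0/W)H+6\leq rH+6.
\end{equation}

\emph{Second estimate.} Let $\psi_s=j_s^+-x$, so that
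$$\phi_s^+(z)=X_m(z)+\psi_{s'}(gz)-\psi_s(z).$$
We have $\psi_s\in(-1,0]$ on $\{y<a_s\}$, and $\psi_s+t_s\in(-1,0]$ on $\{y>b_s\}$. The middle arc of $\Gamma_s^+$ is the image of a vertical segment under fewer than $\nu$ iterates. So a lift of $\Gamma_s^+$ has horizontal extent at most $\nu\osc X_1$. Hence the quantities
$$P(z)=\frac1W\int_{\mathcal J(z)}\psi_s(z)\,ds,\qquad \bar t=\int_0^1t_s\,ds,\qquad\tau=\bar t/W$$
satisfy $|P|\leq\nu\osc X_1+1$ and $|\tau|\leq\frac17\nu\osc X_1$.

Put $d=d(z)=m\beta+\lfloor y(z)\rfloor-\lfloor y(gz)\rfloor$. Then $|d|<N+1$ and $\mathcal J(z)+m\beta=\mathcal J(gz)+d$. Writing $\mathcal J(gz)=[e_1,e_2)$, we get
$$\int_{\mathcal J(z)}\psi_{s'}(gz)\,ds=WP(gz)+\int_{e_2}^{e_2+d}\psi_s(gz)\,ds-\int_{e_1}^{e_1+d}\psi_s(gz)\,ds.$$
By the choice of $w_1$ and $w_2$, we have $y(gz)<a_s$ in the first integral on the right and $y(gz)>b_s$ in the second. Up to an error of at most $|d|$, these two terms therefore contribute
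$$\int_{e_1}^{e_1+d}t_s\,ds=\bar t\,d+E(0),\qquad\text{where }E(\sigma)=\int_\sigma^{\sigma+m\beta}(t_s-\bar t)\,ds.$$
Here we used that $e_1$ and $d-m\beta$ are integers. The function $E$ is $1$-periodic, has mean zero, and is $(H+4)$-Lipschitz by \eqref{e.dt}. So $|E(0)|\leq H+4$. We have shown that
\begin{equation}\label{e.second}
\Big|\Theta-\Big(X_m+P\circ g-P+\tau d+\frac{E(0)}W\Big)\Big|\leq\frac{N+1}W\leq\frac12.
\end{equation}

Now sum \eqref{e.second} along $z,gz,\dots,g^{n-1}z$. The sum of the values of $d$ differs from $mn\beta-Y_{mn}(z)$ by less than $1$. With \eqref{e.first}, this gives
$$\osc(X_{mn}-\tau Y_{mn})\leq n(rH+7)+4\sup|P|+2|\tau|,$$
which implies the required inequality. Also $|\Theta-X_m|\leq H+3$. Dividing the same sum by $n$ and letting $n\to\infty$, we find
\[|\tau|\,m(\beta-\rho^+)\leq H+3+\frac{H+N+5}W\leq2H+4.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.explicit}(2)]
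Take $m=\lceil14/\ell\rceil$ and $N=m(\osc Y_1+\beta-\rho^+)$. For every $\tau$, the function $x-\tau y$ has oscillation at least $\ell$ on $\Rot(F)$. Letting $n\to\infty$ in Proposition \ref{p.main} gives $m\ell\leq rm\osc X_1+7$. Thus $r\geq\ell/(2\osc X_1)$, and
$$V\leq\frac{3N+9}{r}\leq\frac{6\osc X_1}\ell\,(N+3).$$
Let $\beta\downarrow\rho^+$. The lower bound follows by reflecting $y$.
\end{proof}

\subsection{Segments of arbitrary slope}

We apply Proposition \ref{p.main} in a sequence of rational directions approaching that of the segment. Any growth of the deviations from one time scale to the next lowers the mean horizontal oscillation. Since the latter cannot fall below $\ell$, the total growth is bounded.

\begin{proof}[Proof of Theorem \ref{t.segment}]
Use orthonormal coordinates $x,y$ with $y=\langle\cdot,v\rangle$. In them, $\Z^2$ is a lattice $\Lambda$ of covolume $1$ whose non-zero vectors have length at least $1$. Put $D=\max\|F(z)-z\|$. The letter $C$ denotes constants depending only on $D$ and $\ell$. Let
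$$\Phi(n)=\max_{0\leq i\leq n}\max|Y_i-i\alpha|,\qquad h_n=\frac{\osc X_n}n.$$
The function $\Phi$ is non-decreasing and subadditive, with $\Phi(n)\leq2Dn$ and $\Phi(n)=o(n)$. Also $\ell\leq h_n\leq2D$, and $h_n\leq h_m$ whenever $m$ divides $n$. We must show that $\Phi\leq C$.

\smallskip
\emph{Step 1: one rational direction.} Let $(\lambda,\theta\lambda)\in\Lambda$ be primitive, with $\lambda\geq\frac12$ and $|\theta|\lambda\leq1$. In the coordinates
$$\big(x/\lambda,\ \lambda(y-\theta x)\big),$$
the lattice is generated by $(1,0)$ and a vector $(\xi,1)$. The vertical displacement becomes $Y_n'=\lambda(Y_n-\theta X_n)$.

Choose an integer $m\geq\lambda$ and a number $\gamma>2D|\theta|$ such that $\beta=\lambda(\alpha+\gamma)$ is rational. Since $|\theta X_n|\leq n\gamma/2$, the number $\beta$ exceeds the new value of $\rho^+$ by at least $\lambda\gamma/2$. In \eqref{e.data} we may take
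\begin{equation}\label{e.NV}
N=\lambda(\Phi(m)+2m\gamma),\qquad\text{and we have}\qquad Y_n-n\alpha\leq V/\lambda+2n\gamma.
\end{equation}
Apply Proposition \ref{p.main}, in which now $H=mh_m/\lambda$. It gives $\lambda^2|\tau|\leq C/\gamma$. As $\osc Y_n'\leq2\lambda(\Phi(n)+Dn|\theta|)$, we obtain for every multiple $n$ of $m$
\begin{equation}\label{e.drop}
h_n\leq r\,h_m+C\Big(\frac\lambda m+\frac{|\theta|}\gamma+\frac{\Phi(n)}{\gamma n}+\frac\nu n\Big).
\end{equation}

For a first estimate, take $m=\lceil C_1\lambda\rceil$ and $\gamma>C_1|\theta|$, with $C_1=C_1(D,\ell)$ large. Letting $n\to\infty$ in \eqref{e.drop} gives $r\geq\ell/(4D)$, so $V\leq C(N+1)$. Now let $\gamma\downarrow C_1|\theta|$ in \eqref{e.NV}, and repeat the argument with $y$ reflected. This yields
\begin{equation}\label{e.crude}
\Phi(n)\leq C\big(\Phi(\lceil\lambda\rceil)+1+n|\theta|\big)\leq C(\lambda+n|\theta|)\qquad(n\geq0).
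\end{equation}

\smallskip
\emph{Step 2: choice of the directions.} By Minkowski's theorem, for each $R\geq2$ there is a primitive vector of $\Lambda$ with $0\leq x\leq R$ and $|y|\leq1/R$. It necessarily has $x\geq\frac12$. Let $(\lambda_i,y_i)$ be such a vector for $R=R_i$, where
$$R_0=2,\qquad R_{i+1}=4\lambda_i^{1/2}/|y_i|.$$
We stop at the index $i_*$ if $y_{i_*}=0$, and otherwise put $i_*=\infty$. Let $\theta_i=y_i/\lambda_i$.

We have $\lambda_i|y_i|\leq1$ and $|y_{i+1}|\leq|y_i|/2$. So consecutive vectors are independent, and
$$1\leq\lambda_i|y_{i+1}|+\lambda_{i+1}|y_i|\leq\tfrac12+\lambda_{i+1}|y_i|.$$
It follows that
\begin{equation}\label{e.dioph}
\lambda_{i+1}\geq\lambda_i/2,\qquad\lambda_{i+2}\geq2\lambda_i^{3/2},\qquad|\theta_i|\lambda_{i+1}\leq4\lambda_i^{-1/2}.
\end{equation}
In particular $\lambda_i$ grows at least doubly exponentially, at a universal rate.

For $i\leq i_*$, let $m_i$ be the least power of $2$ with $m_i\geq2^{i+1}\lambda_i$. For $i>i_*$, put $m_i=m_{i_*}^3$. Then $m_i$ divides $m_{i+1}$, and $m_{i+5}\geq\lambda_{i+1}^{9/4}$ for $i<i_*$. By \eqref{e.crude} and \eqref{e.dioph},
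\begin{equation}\label{e.start}
\Phi(m_0)\leq C,\qquad\Phi(m_{i+1})\leq C(\Phi(m_i)+2^i)\quad(i<i_*).
\end{equation}

\smallskip
\emph{Step 3: summable losses.} Let $i_0\leq i<i_*$, with $i_0=i_0(D,\ell)$ large. Apply Step 1 to $(\lambda_i,y_i)$, taking
$$m=m_i,\qquad n=m_{i+5},\qquad 2^{-i}\leq\gamma\,m_{i+1}\leq2^{1-i}.$$
By \eqref{e.dioph},
$$\frac{\lambda_i}m\leq2^{-i},\qquad\frac{|\theta_i|}\gamma\leq C4^i\lambda_i^{-1/2}\leq C2^{-i},\qquad\frac{\lambda_i}{\gamma n}\leq C4^i\lambda_{i+1}^{-1/4}\leq C2^{-i}.$$
In particular $\gamma>2D|\theta_i|$, as required. By \eqref{e.crude}, we have $Y'_p-p\beta\leq\lambda_i(C\lambda_i-p\gamma/4)$ for all $p\geq0$, so we may take $\nu\leq C\lambda_i/\gamma$. Bounding $\Phi(n)$ by \eqref{e.crude} as well, we see that \eqref{e.drop} becomes
$$h_{m_{i+5}}\leq r\,h_{m_i}+C2^{-i}.$$
Hence $1/r\leq1+\eps_i$, where
$$\eps_i=\frac2\ell\big(h_{m_i}-h_{m_{i+5}}+C2^{-i}\big).$$
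The sequence $h_{m_i}$ is non-increasing and lies in $[\ell,2D]$, so $\sum_i\eps_i\leq C$.

The definition of $r$ now gives $V\leq(1+3\eps_i)N+C$. Insert this in \eqref{e.NV}, and do the same with $y$ reflected. We obtain
$$\Phi(m_{i+1})\leq(1+3\eps_i)\,\Phi(m_i)+C2^{-i}.$$
Together with \eqref{e.start} for $i<i_0$, this bounds $\Phi(m_i)$ by $C$ for all indices $i\leq i_*$. If $i_*=\infty$, the proof is complete. Otherwise, apply the first inequality of \eqref{e.crude} to the last vector, for which $\theta=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.FM}]
The first assertion follows from Theorems \ref{t.segment} and \ref{t.PS}. For the second, suppose that the segment has no rational point, while its line passes through a rational point $P$. The slope is then irrational, so the segment misses the horizontal line through $P$. Send this horizontal line to infinity by an element of $\mathrm{SL}(3,\Z)$. The image of the segment is bounded and has no rational point. Its slope is rational, being determined by the image of $P$. By Theorem \ref{t.proj} it is a rotation set, which contradicts the first assertion.
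\end{proof}

\section{Examples: optimality of the thresholds}\label{s.ex}

We finish the proof of Theorem \ref{t.sharp}. Fix $N>0$ and a small $\eps>0$. Since $M$ is continuous, it suffices to find examples with $N(F)\leq N+3\eps$ and an orbit climbing at least $M(N)-7\eps$.

In each case we start from an area-preserving $F_0\in\cH_k$ with $N(F_0)\leq2\eps$ that has an invariant essential simple closed curve $c\subset\{\eps<y<1-\eps\}$. We also choose points $z^+\in c$ and $z^-\in T^{-1}c$. Let $O$ be the annulus between $T^{-1}c$ and $c$. When $k=0$, we remove from $O$ two fixed points with the required rotational difference.

Lemma \ref{l.pert} gives an area-preserving $F_1$, arbitrarily close to $F_0$, which keeps $c$ and these fixed points, and which has an orbit passing arbitrarily close to $z^-$ and $z^+$. The example is $F=hF_1h^{-1}$ for a suitable $h\in\cH_0$. It lifts a non-wandering map and has bounded diffusion.

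\subsection{The threshold $N+2$}
Let $F_0(x,y)=(x+g(y),y)$, where $g$ is continuous, $g(y+1)=g(y)+k$, and $g=0$ on $[\eps,1-\eps]$. If $k=0$, require also $g(0)=\rho$. Put $z^\pm=\pm(\frac14,1-2\eps)$, and let $c$ be a graph through $z^+$ and $Tz^-$. Take
$$h(x,y)=\big(x,\ y+\tfrac N2\sin2\pi x\big).$$
Then $N(F)\leq N+\eps$, and an orbit climbs at least $N+2-5\eps$.

\subsection{Rotational difference one}
Take an area-preserving homeomorphism supported in $(\frac18,\frac78)\times(-\eps,\eps)$ modulo $\Z^2$ that exchanges $(\frac14,0)$ and $(\frac34,0)$. Let $F_0$ be this map followed by the translation by $(\frac12,0)$. The two points are fixed in $\A$, with rotation numbers $1$ and $0$. Put $z^\pm=\pm(\frac1{16},1-2\eps)$, and let $c$ be a $\frac12$-periodic graph through $z^+$ and $Tz^-$.

Take $h(x,y)=(x,y+g(x))$, where $|g|\leq N$, $g(\pm\frac1{16})=\pm N$, and $g$ is supported in $|x|\leq\frac18$ modulo $1$. The map $F_1$ sends this strip off itself, so $h$ moves at most one of the points $z$ and $F_1z$. Thus $N(F)\leq N+3\eps$, and an orbit climbs at least $2N+2-5\eps$.

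\subsection{A single Dehn twist}
By reflection we may assume $k=1$. Let $\sigma=\{0\}\times[-4\eps,4\eps]$. Choose $c$ smooth, so that in $\T^2$ it meets $\sigma$ exactly at $(0,\pm3\eps)$ and is horizontal near these points. Take a smooth Hamiltonian on $\T^2$ that vanishes on $c$ and equals $(y^2-9\eps^2)/2$ near $\sigma$. For small $t>0$, its flow $\varphi_t$ preserves $c$ and is given near $\sigma$ by $(x-ty,y)$.

Let $F_0$ be $\varphi_t$ followed by $(x+g(y),y)$. Here $g$ increases affinely from $0$ to $1$ on $[-\eps,\eps]$, equals $1$ on $[\eps,1-\eps]$, and satisfies $g(y+1)=g(y)+1$. On $\sigma$ we have $0<g(y)-ty<1$. Hence, for small $\eta>0$, both $F_0$ and $F_1$ send $[-\eta,\eta]\times[-4\eps,4\eps]$ off the strip $|x|\leq\eta$ modulo $1$. Put $z^\pm=\pm(\eta/2,1-3\eps)$.

Let $B=\min\{N,(N+1)/2\}$. Let $R$ be the continuous $1$-periodic function that is affine on $[1-4\eps,1-3\eps]$ and satisfies
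$$R(y)=\max\{B-(1-\eps)(y+3\eps),\,0\}\qquad\text{on }[-3\eps,1-4\eps].$$
Let $\chi:\R/\Z\to[0,1]$ be continuous and supported in $(0,\eta)$, with $\chi(\eta/2)=1$. The slopes of $R$ exceed $-1$, so
$$h(x,y)=\big(x,\ y+\chi(x)R(y)-\chi(-x)R(-y)\big)$$
is a homeomorphism.

If $|y(z)|\leq4\eps$ modulo $1$, then $h$ moves at most one of $z$ and $F_1z$, and by at most $B\leq N$. At all other heights,
$$R(y)+R(-y)\leq\max\{B,\,2B-1+\eps\}\leq N+\eps.$$
Thus $N(F)\leq N+2\eps$ when $t$ and the perturbation are small enough. Finally, $h$ raises $z^+$ by $B$ and lowers $z^-$ by $B$. So an orbit climbs at least $2B+2-7\eps=\min\{2N+2,N+3\}-7\eps$. \qed

\end{document}
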